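\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Nonuniqueness for swirl-free Euler flows in critical Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Axisymmetric data without swirl in $H^s(\R^3)$, $s>\frac52$, generate a global solution of the Euler equations which is unique among all weak solutions satisfying the energy inequality. We show that uniqueness fails at $s=\frac52$. There are arbitrarily small swirl-free data in $H^{5/2}$ with infinitely many bounded, energy-conserving weak solutions, all of them axisymmetric without swirl. The same holds in every critical Besov space with summability index $q>1$. For these data no solution, symmetric or not, keeps its vorticity in $L^2\cap BMO$.
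\end{abstract}

\section{Introduction}

\subsection{Main results}

We study the initial value problem for the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:Euler}\tag{Euler}
\left\{
\begin{aligned}
&\rd_t u+\dv(u\otimes u)+\nabla p=0,\\
&\dv u=0 .
\end{aligned}
\right.
\end{equation}
Write $r=(x_1^2+x_2^2)^{1/2}$ and $z=x_3$. A vector field is called \emph{swirl-free} if it has the form $u_r(r,z)e_r+u_z(r,z)e_z$. A \emph{weak solution} on $[0,T]$ with datum $u_0$ is a divergence-free field $v\in L^\infty(0,T;L^2)$ such that
\[
\int_0^T\!\!\int \big(v\cdot\rd_t\psi+v\otimes v:\nabla\psi\big)\ud x\ud t+\int u_0\cdot\psi(0)\ud x=0
\]
for all divergence-free $\psi\in C_c^\infty([0,T)\times\R^3)$. It is \emph{admissible} if $\nrm{v(t)}_{L^2}\le\nrm{u_0}_{L^2}$ for a.e.\ $t$. Our first theorem says that a swirl-free datum of critical regularity need not determine its admissible solution.

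\begin{maintheorem}[Nonuniqueness]\label{thm:main}
Let $\epsilon>0$ and $1<q\le2$. There is a divergence-free, swirl-free field $u_0$ with continuous, compactly supported vorticity and
\[
\nrm{u_0}_{H^{5/2}}+\nrm{u_0}_{B^4_{1,q}}<\epsilon
\]
such that, for every $0<\delta\le1$, \eqref{eq:Euler} has the following bounded swirl-free weak solutions on $[0,\delta]$ with datum $u_0$:
\begin{enumerate}
\item[(i)] one which conserves energy and has vorticity in $L^\infty_tL^p$ for all $p<\infty$;
\item[(ii)] uncountably many with $\nrm{v(t)}_{L^2}=\nrm{u_0}_{L^2}$ for a.e.\ $t$;
\item[(iii)] uncountably many for which $\nrm{v(t)}_{L^2}$ is, outside a null set of times, nonincreasing and strictly smaller than $\nrm{u_0}_{L^2}$.
\end{enumerate}
\end{maintheorem}

The solutions separate immediately, so the datum cannot have a solution in any class with the weak--strong uniqueness property. This gives a nonexistence statement which requires no symmetry of the solution.

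\begin{maintheorem}[Nonexistence]\label{thm:nonexist}
Let $u_0$ be as in Theorem \ref{thm:main} and let $\delta>0$. There is no weak solution $u$ on $[0,\delta]$ with datum $u_0$ and $\curl u\in L^\infty(0,\delta;L^2\cap BMO)$.
\end{maintheorem}

\begin{remark}
Some comments on the scope of the theorems are in order.
\begin{itemize}
\item We have $B^4_{1,q}\subset B^{1+3/p}_{p,q'}$ for $1\le p\le\infty$ and $q'\ge q$. Hence the theorems cover all critical Besov spaces with summability index larger than $1$, and all the spaces $W^{1+3/p,p}$ with $1<p<\infty$.
\item This range is sharp. Finite energy data in $B^{1+3/p}_{p,1}$ have a local Lipschitz solution \cite{PP}, and every admissible solution coincides with it \cite{BDS}.
\item The solutions in (ii) and (iii) come from convex integration. We claim neither integrability of their vorticity nor a local energy inequality. Whether $u_0$ has two solutions of type (i) is not decided here.
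\end{itemize}
\end{remark}

\subsection{Well-posedness theory for swirl-free flows}

The known results can be arranged by regularity.
\begin{itemize}
\item \textbf{Strong solutions: global existence and uniqueness}. If $\curl u=\omega e_\theta$, then $\omega/r$ is transported. This yields global regularity \cite{UY}, in particular in $H^s$ for $s>\frac52$ \cite{SY}. Danchin \cite{Dan} proved global existence and uniqueness when $\omega_0\in L^\infty\cap L^{3,1}$ and $\omega_0/r\in L^{3,1}$. Abidi--Hmidi--Keraani \cite{AHK} treated critical Besov spaces with summability index $1$; see also \cite{DJ}.
\item \textbf{Critical spaces: loss of regularity}. Bourgain--Li \cite{BL1,BL2} showed that $H^{5/2}$ regularity can be lost instantly. Kim--Jeong \cite{KJ} gave a short proof with swirl-free data, based on growth of the vorticity maximum. Bang--Cheskidov \cite{BC} proved that boundedness of the vorticity can fail instantly once $L^{3,1}$ in Danchin's condition is replaced by $L^{3,q}$ with $q>1$. These results do not rule out a unique solution of slightly lower regularity. In the planar examples of \cite{BL1,EJ} there is indeed such a solution.
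\item \textbf{Weak solutions: nonuniqueness}. Data with infinitely many admissible solutions were found by De Lellis--Sz\'ekelyhidi \cite{DS}. Further examples include vortex sheets \cite{Sz}, planar power-law vortices \cite{Men}, and $C^\gamma$ data with $\gamma<\frac13$ \cite{DRS}. Convex integration in the swirl-free class was carried out by Brkic--Wiedemann \cite{BW}. In the plane, unforced nonuniqueness with unbounded $L^p$ vorticity has recently been obtained in \cite{Choi,Coi,HQSZ}.
\end{itemize}
Theorem \ref{thm:main} shows that in the swirl-free class, uniqueness of admissible solutions ends at the same Sobolev exponent as the theory of strong solutions. Theorem \ref{thm:nonexist} strengthens the loss of bounded vorticity in \cite{KJ,BC} to a loss of $BMO$. The proofs rely on vortex stretching and say nothing about planar data in $H^2$.

\section{Ingredients of the proof}

\subsection{Strategy for singular data}

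A \emph{subsolution} is a pair $(u,\Sigma)$, with $\Sigma\ge0$ a symmetric matrix field, such that
\begin{equation}\label{eq:sub}
\rd_tu+\dv(u\otimes u+\Sigma)+\nabla p=0,\qquad \dv u=0 .
\end{equation}
Convex integration turns it into weak solutions with $|v|^2=|u|^2+\tr\Sigma$. Since
\begin{equation}\label{eq:energy}
\frac{d}{dt}\nrm{u}_{L^2}^2=2\int\Sigma:\nabla u\ud x,
\end{equation}
these solutions are admissible if the stress removes energy from $u$ at least as fast as $c(t)=\int\tr\Sigma$ grows. A stress placed in a shear of rate $\Lambda(t)$ permits $c'\simeq\Lambda c$. To start from $c(0)=0$, one needs $\Lambda$ to be nonintegrable at $t=0$. In \cite{Sz,Men}, the required shear is part of the initial datum.

\subsection{Difficulties in the critical case}

The velocity gradient of an $H^{5/2}$ field at scale $e^{-n}$ is $o(\sqrt n)$, and this scale holds an exponentially small amount of energy. Raising $c$ by a fixed factor at each scale would thus take a total time of at least $\sum n^{-1/2}=\infty$. A much stronger shear has to be produced by the flow.

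\medskip
\noindent\textit{Elongated bubbles}. We use lacunary vortex rings with amplitudes $n^{-\alpha}$, each stretched by the larger ones. We estimate the stretching by summing over the lifetimes of the bubbles, as in Jeong--Kim \cite{JK} and \cite{KJ}; see \cite{BL1,EJ} for the origin of such data. This gives a factor $n^{\gamma}$ with some $\gamma>0$, whereas we need $\gamma$ large. We therefore extend each bubble along a streamline of the hyperbolic flow. Its lifetime is multiplied by a large constant, while the strain that it induces stays bounded.

\medskip
\noindent\textit{Thin layers}. The stretched ring is a thin shear layer which turns over many times, and we have no control of its shape. We use only its mean distance from the symmetry plane. By a monotonicity formula of Choi--Jeong \cite{CJ}, self-interaction cannot increase this distance. As a result, an explicit stress does work of a definite sign on the layer. The layers are used one after another, from small scales to large, and the stress is kept too weak to disturb them.

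\subsection{Organization of the paper}

Section \ref{sec:key} contains the velocity estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:nonunique}, and Theorem \ref{thm:nonexist} in Section \ref{sec:nonexist}.

\section{The Key Lemma}\label{sec:key}

For a swirl-free field we put $\xi=(\rd_ru_z-\rd_zu_r)/r$, so that $\curl u=\xi\,(x_2,-x_1,0)$. The Biot--Savart law reads $u=U[\xi]$, where
\begin{equation}\label{eq:BS}
U[\xi](x)=\frac1{4\pi}\int\xi(y)\,(y_2,-y_1,0)\times\frac{x-y}{|x-y|^3}\ud y .
\end{equation}
A scalar function will be called \emph{odd} if it depends only on $(r,z)$ and is odd in $z$. For odd $\xi$ we have $U[\xi](0)=0$, and $U_z[\xi]=0$ on $\{z=0\}$. If $\xi$ also vanishes near the origin, then
\begin{equation}\label{eq:ell}
\nabla U[\xi](0)=\ell[\xi]\diag(1,1,-2),\qquad \ell[\xi]:=\int K\xi\ud x,\qquad K(x):=\frac3{8\pi}\frac{r^2z}{|x|^5}.
\end{equation}
Indeed, this matrix is symmetric, trace-free and commutes with rotations about the axis. Its last diagonal entry is found by differentiating
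$U_z(ze_3)=-\frac1{4\pi}\int(y_1^2+y_2^2)\,\xi(y)\,|ze_3-y|^{-3}\ud y$.

We start with two elementary facts. The second is the monotonicity formula of \cite{CJ}.

\begin{lemma}\label{lem:basic}
Let $\xi\in C_c^\infty(\R^3)$ be odd.
\begin{enumerate}
\item[(a)] If $\supp\xi\subset B_1$, then $|U[\xi](x)|\le C\nrm{\xi}_{L^\infty}\min\{|x|,1\}$.
\item[(b)] We have $\int_{z>0}U_z[\xi]\,\xi\ud x\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound by $C\nrm{\xi}_{L^\infty}$ is clear. For $|x|\le1$, subtract $U[\xi](0)=0$ from \eqref{eq:BS}. The region $|y|\le2|x|$ contributes at most $C\nrm{\xi}_{L^\infty}|x|^2$. The rest contributes at most $C\nrm{\xi}_{L^\infty}|x|\int_{B_1}|y|^{-2}\ud y$.

(b) Write $U=U[\xi]$. We integrate by parts, using $U_z|_{z=0}=0$, $U_r|_{r=0}=0$ and $\rd_zU_z=-\rd_rU_r-U_r/r$:
\[
\frac1{2\pi}\int_{z>0}U_z\xi\ud x=\iint_{r,z>0}U_z(\rd_rU_z-\rd_zU_r)\ud r\ud z
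=-\frac12\int_0^\infty U_z(0,z)^2\ud z-\iint_{r,z>0}\frac{U_r^2}{r}\ud r\ud z .\qedhere
\]
\end{proof}

The next lemma is a version, for well-separated rings, of the hyperbolic approximation of Kiselev--\v Sver\'ak \cite{KS}. Its constants do not depend on the maximum of the vorticity. For $M\ge32$ let
\[
\cA=\{M^{-1}\le r\le M,\ |z|\le M\},\qquad \cA^*=\{(4M)^{-1}\le r\le3M,\ |z|\le M\}.
\]

\begin{lemma}[Key Lemma]\label{lem:key}
Let $k$ range over a finite interval of integers. Suppose that radii $R_k>0$ and smooth odd functions $\xi_k$ satisfy
\begin{equation}\label{eq:sep}
R_{k+1}\le\frac{R_k}{16M^2},\qquad \supp\xi_k\subset R_k\cA,
\end{equation}
\begin{equation}\label{eq:size}
\nrm{\xi_k}_{L^\infty}^2\nrm{\xi_k}_{L^1}\le\eta^3,\qquad \nrm{\xi_k}_{L^1}\le\eta R_k^2 .
\end{equation}
Then, with $C$ depending only on $M$,
\begin{equation}\label{eq:self}
\nrm{U[\xi_k]}_{L^\infty}\le C\eta R_k,\qquad |\ell[\xi_k]|\le C\eta .
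\end{equation}
Moreover, on $R_n\cA^*$ we have
\begin{equation}\label{eq:key}
\sum_{k\ne n}U[\xi_k](x)=\Big(\sum_{k<n}\ell[\xi_k]\Big)(x_1,x_2,-2z)+W(x),\qquad |W|\le C\eta R_n,\quad |W_z|\le C\eta|z| .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:self} follows from \eqref{eq:BS} and
$\int|\xi(y)||x-y|^{-2}\ud y\le C\nrm{\xi}_{L^\infty}^{2/3}\nrm{\xi}_{L^1}^{1/3}$.
The second follows from $|K(x)|\le|x|^{-2}$. Now let $x\in R_n\cA^*$, so that $R_n/(4M)\le|x|\le4MR_n$.

\medskip
\noindent\textit{(i) $k<n$}. The field $U[\xi_k]$ is harmonic in the ball of radius $R_k/M$, and $|x|\le R_k/(4M)$. By \eqref{eq:self}, its second derivatives are bounded by $C\eta/R_k$ on the segment $[0,x]$. Hence $W_k:=U[\xi_k]-\ell[\xi_k](x_1,x_2,-2z)$ satisfies
\[
R_n^{-1}|W_k(x)|+|\nabla W_k(x)|\le C\eta R_n/R_k .
\]

\noindent\textit{(ii) $k>n$}. On $\supp\xi_k$ we have $|y|\le2MR_k\le|x|/2$. By \eqref{eq:BS} and \eqref{eq:size}, the field $W_k:=U[\xi_k]$ satisfies
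\[
R_n^{-1}|W_k(x)|+|\nabla W_k(x)|\le C\eta(R_k/R_n)^3 .
\]

Summing over $k\neq n$ gives $R_n^{-1}|W|+|\nabla W|\le C\eta$ on $R_n\cA^*$. The vertical segment from $x$ to the plane $\{z=0\}$ lies in $R_n\cA^*$, and $W_z$ vanishes on that plane. This gives the bound on $W_z$.
\end{proof}

\section{Nonuniqueness}\label{sec:nonunique}

We first show that convex integration can be performed without leaving the swirl-free class. A symmetric matrix field is \emph{meridional} if it has the form $\Sigma=\sum_{a,b\in\{r,z\}}\Sigma_{ab}(t,r,z)\,e_a\otimes e_b$. We identify it with the $2\times2$ matrix $(\Sigma_{ab})$. For meridional matrix fields and swirl-free vector fields,
\begin{equation}\label{eq:div}
r\dv\Sigma=\dv_{r,z}(r\Sigma),\qquad r\dv u=\dv_{r,z}(ru).
\end{equation}

\begin{proposition}\label{prop:ci}
Let $u\in C([0,1];L^2)$ be bounded, continuous and swirl-free. Let $\Sigma$ be bounded, compactly supported and meridional, and suppose that \eqref{eq:sub} holds in distributions. Assume that $(\Sigma_{ab})$ is continuous and positive definite on a nonempty open set $\mathcal O\subset\{(t,r,z):0<t<1,\ r>0\}$, and vanishes a.e.\ outside $\mathcal O$. Then there are bounded swirl-free weak solutions $v$ with datum $u(0)$ and
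\[
|v|^2=|u|^2+\tr\Sigma\quad\text{a.e.}
\]
They have uncountably many distinct restrictions to $(0,\delta)$ whenever $\mathcal O$ meets $\{t<\delta\}$.
\end{proposition}

\begin{proof}
This is the Baire category argument of \cite{DS} with the weight $r$; compare \cite{Chi,BW}. We use the following result \cite[Lemma 3.7]{CDK}. \emph{Let $\tilde v\in\R^2$, let $P$ be a positive definite $2\times2$ matrix, and let $\Omega\subset\R\times\R^2$ be a nonempty open set. Then there are a bounded vector field $w$ and a bounded symmetric trace-free matrix field $G$, both vanishing outside $\Omega$, such that}
\begin{equation}\label{eq:lin}
\dv w=0,\qquad\rd_tw+\dv G=0\qquad\text{in }\mathcal D'(\R\times\R^2)
\end{equation}
\emph{and $G=(\tilde v+w)\otimes(\tilde v+w)-\tilde v\otimes\tilde v-P$ a.e.\ in $\Omega$.}

Fix an open cube $Q\Subset\mathcal O$ and work in the variables $(t,r,z)$. For a pair $(w,G)$ with $G$ symmetric and trace-free, put
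\[
D(w,G)=r\Sigma+r\,u\otimes u+G-\frac{(ru+w)\otimes(ru+w)}{r}.
\]
This is a concave function of $(w,G)$ in the matrix order. Let $X_0$ be the set of pairs in $C_c^\infty(Q)$ which solve \eqref{eq:lin} and satisfy $D(w,G)>0$ on $\overline Q$. It is convex and contains $(0,0)$. It is bounded in $L^\infty$: the inequality $\tr D\ge0$ bounds $w$ and $\tr D$, and hence also $G$. The weak $L^2$ closure $X$ of $X_0$ is therefore a convex compact metric space.

We claim that every $(w,G)\in X_0$ is the weak limit of pairs $(w^k,G^k)\in X_0$ with
\begin{equation}\label{eq:gain}
\liminf_{k\to\infty}\int_Q\frac{|w^k-w|^2}{r}\ge\frac15\int_Q\tr D(w,G).
\end{equation}
Divide $Q$ into $k^3$ equal cubes $Q_j$. Let $r_j,m_j,D_j$ be the values of $r$, $ru+w$, $D(w,G)$ at the center of $Q_j$, and let $Q_j'$ be the concentric cube of half the volume. Apply the quoted result with $\tilde v=m_j/\sqrt{r_j}$ and $P=D_j/2$, and rescale the vector field and time by $\sqrt{r_j}$. This gives uniformly bounded solutions $(w_j,G_j)$ of \eqref{eq:lin} which vanish outside $Q_j'$ and satisfy
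\begin{equation}\label{eq:frozen}
D_j+\frac{m_j\otimes m_j}{r_j}+G_j-\frac{(m_j+w_j)\otimes(m_j+w_j)}{r_j}\ge\frac{D_j}2,
\end{equation}
with equality on $Q_j'$. Testing \eqref{eq:lin} with linear functions shows that $w_j$ and $G_j$ have mean zero. Taking the trace in \eqref{eq:frozen} on $Q_j'$ then gives $\int|w_j|^2/r_j=\frac14|Q_j|\tr D_j$.

Mollify $(w_j,G_j)$ so slightly that its support stays in $Q_j$ and this integral stays above $\frac15|Q_j|\tr D_j$. By concavity, \eqref{eq:frozen} is preserved. Set $(w^k,G^k)=(w,G)+\sum_j(w_j,G_j)$. By uniform continuity this pair lies in $X_0$ for large $k$. It converges weakly to $(w,G)$ because the means vanish, and \eqref{eq:gain} follows.

The identity map from $X$ to $L^2$ with its norm topology is a pointwise limit of continuous maps, namely mollifications. Its points of continuity are thus residual in $X$. Take such a point and approximate it weakly by $(w_i,G_i)\in X_0$. Perturb each of these as in \eqref{eq:gain}, with $k=k(i)$ so large that the perturbed sequence has the same weak limit. Both sequences then converge strongly, which forces $\int_Q\tr D(w_i,G_i)\to0$. Hence $D=0$ a.e.\ at every point of continuity. The convex set $X$ has more than one element by \eqref{eq:gain}, so it has no isolated points. There are thus uncountably many pairs with $D=0$, and each is determined by $w$.

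Finally, cover $\mathcal O$ up to a null set by disjoint cubes $Q\Subset\mathcal O$, and choose such a pair in each. Let $(w,G)$ be their sum and $v=u+w/r$. Then $G=r(v\otimes v-u\otimes u-\Sigma)$, and $\tr G=0$ is the required identity for $|v|^2$. By \eqref{eq:div}, \eqref{eq:lin} and dominated convergence,
\[
\dv(v-u)=0,\qquad \rd_t(v-u)+\dv(v\otimes v-u\otimes u-\Sigma)=0
\]
in $\mathcal D'(\R\times\R^3)$, after extension by zero in time. Adding \eqref{eq:sub} shows that $v$ is a weak solution with datum $u(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The argument has six steps.

\medskip
\noindent\textbf{1. Choice of initial data}. Fix $\alpha\in(1/q,1)$ and put $\beta=1-\alpha$. With $K$ from \eqref{eq:ell}, define the absolute constants
\[
c_0=\frac12\int_{\{2\le r^2|z|\le3,\ 1\le r\le2\}}|K|\ud x,\qquad C_0=2\int_{\{1\le r^2|z|\le4\}}|K|\ud x .
\]
The second integral is bounded by a multiple of $\int_0^\infty\min\{r^{10},r^{-5}\}\,r^{-1}\ud r$, so it is finite. Set
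\[
s=\frac{15C_0}{c_0\beta},\qquad M=32e^{2s},\qquad \rho_n=(32M^2)^{-n},\qquad a_n=n^{-\alpha}.
\]
Take a smooth odd function $\phi$ such that, in $\{z>0\}$,
\begin{itemize}
\item $0\le\phi\le1$, and $\phi$ is supported in $\{1\le r^2z\le4,\ e^{-s}/2\le r\le4\}$;
\item $\phi=1$ on $\{2\le r^2z\le3,\ e^{-s}\le r\le2\}$.
\end{itemize}
Then $\nrm{\phi}_{L^1}\ge1$ and
\begin{equation}\label{eq:suppphi}
\supp\phi\subset\{2/M\le r\le M/2,\ |z|\le M/2\}.
\end{equation}
The matrices $A_S=\diag(e^S,e^S,e^{-2S})$ preserve volume and the quantity $r^2z$. Hence $F(S):=\int K(A_Sx)\phi(x)\ud x$ satisfies
\begin{equation}\label{eq:F}
F(S)\le C_0/2\quad\text{for all }S,\qquad F(S)\ge2c_0\quad\text{for }0\le S\le s .
\end{equation}
Our datum is
\begin{equation}\label{eq:data}
u_0=\sum_{n\ge n_0}U[\xi_{n,0}],\qquad \xi_{n,0}(x)=a_n\rho_n^{-1}\phi(x/\rho_n).
\end{equation}
From now on $C$ may depend on $\alpha$ and $\phi$ only. We take $n_0$ large, so that $\eta:=a_{n_0}\nrm{\phi}_{L^1}$ is small. A second index $n_1\ge n_0^2$ is taken large after $n_0$ has been fixed.

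The vorticities of the terms in \eqref{eq:data} have disjoint supports, which shrink to the origin, and have size $Ca_n$. So $\curl u_0$ is continuous and compactly supported. The moments of order zero and one of $\phi\,(x_2,-x_1,0)$ vanish by symmetry. Thus $V=U[\phi]$ and all its derivatives are $O(|x|^{-4})$, and in particular integrable. Since $U[\xi_{n,0}]=a_n\rho_nV(\cdot/\rho_n)$, its Littlewood--Paley pieces obey
\[
2^{4j}\nrm{\Delta_jU[\xi_{n,0}]}_{L^1}\le Ca_n\min\{(2^j\rho_n)^4,(2^j\rho_n)^{-1}\}.
\]
Schur's test gives $\nrm{u_0}_{H^{5/2}}\le C\nrm{u_0}_{B^4_{1,q}}\le C(\sum_{n\ge n_0}n^{-\alpha q})^{1/q}$, which tends to $0$ as $n_0\to\infty$.

\medskip
\noindent\textbf{2. Preliminary bounds for truncated data}. Fix $J>n_1$ and keep only the terms $n\le J$ of \eqref{eq:data}. Let $u$ be a smooth finite energy solution of \eqref{eq:sub} on $[0,T]$, $T\le1$, with this datum and a given meridional stress $\Sigma$. We assume that $\Sigma$ is piecewise smooth in $t$, smooth in $x$ and supported away from the axis, with $\Sigma_{rr},\Sigma_{zz}$ even in $z$ and $\Sigma_{rz}$ odd. Then $u=U[\xi]$ with $\xi$ odd, and
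\[
\rd_t\xi+u\cdot\nabla\xi=f:=\frac{\rd_z(\dv\Sigma)_r-\rd_r(\dv\Sigma)_z}{r}.
\]
We also assume that
\begin{equation}\label{eq:H}
\supp\Sigma(t)\subset B_{1/2},\qquad\int_0^T\nrm{f(t)}_{L^\infty}\ud t\le\eta .
\end{equation}
Let $\Phi$ be the flow of $u$. Write $\xi=\sum_{n=n_0}^J\xi_n+\zeta$, where $\xi_n(t,\Phi(t,x))=\xi_{n,0}(x)$. Then $\nrm{\zeta(t)}_{L^\infty}\le\int_0^t\nrm{f}_{L^\infty}\le\eta$. The plane $\{z=0\}$ is invariant, so $\xi_n\ge0$ in $\{z>0\}$ and $\ell[\xi_n]\ge0$. Define
\[
\lambda_n(t)=\sum_{n_0\le k<n}\ell[\xi_k(t)],\qquad S_n(t)=\int_0^t\lambda_n,\qquad R_n=\rho_ne^{S_n},\qquad H_n=\rho_ne^{-2S_n}.
\]
Since the norms of $\xi_n$ are conserved and $S_n\ge0$, condition \eqref{eq:size} holds at all times.

\medskip
\noindent\textbf{Claim I}. On $[0,T]$, condition \eqref{eq:sep} holds and $\supp\zeta\subset B_1$. Moreover,
\begin{equation}\label{eq:ellbounds}
\ell[\xi_n(t)]\le C_0a_n\quad\text{always},\qquad \ell[\xi_n(t)]\ge c_0a_n\quad\text{if }S_n(t)\le s .
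\end{equation}

The first two properties hold with a margin at $t=0$. Suppose that they hold on $[0,t]$. By \eqref{eq:self} we have $S_{n+1}-S_n\le C\eta$, so $R_{n+1}/R_n\le e^{C\eta}/(32M^2)$. Since $R_{n_0}=\rho_{n_0}$, \eqref{eq:self} and Lemma \ref{lem:basic}(a) give $|u|\le C\eta$ everywhere. Hence $\supp\zeta\subset B_{3/4}$. The same lemmas give
\begin{equation}\label{eq:u}
u=\lambda_n(x_1,x_2,-2z)+O(\eta R_n)\qquad\text{on }R_n\cA^* .
\end{equation}
Note that $\nrm{A_S}=e^S$ for $S\ge0$. For $x\in\supp\xi_{n,0}$, Duhamel's formula yields
\begin{equation}\label{eq:flow}
|\Phi(t,x)-A_{S_n(t)}x|\le C\eta\int_0^te^{S_n(t)-S_n(\tau)}R_n(\tau)\ud\tau\le C\eta R_n(t).
\end{equation}
By \eqref{eq:suppphi}, the support of $\xi_n(t)$ lies in the interior of $R_n\cA$ if $\eta$ is small. All the assumptions have been improved, so they hold on $[0,T]$.

Finally, $K$ is homogeneous of degree $-2$ and $|\nabla K|\le C|x|^{-3}$. Thus \eqref{eq:flow} implies
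\[
\ell[\xi_n(t)]=\int K(\Phi(t,x))\,\xi_{n,0}(x)\ud x=a_n\big(F(S_n(t))+O(\eta)\big),
\]
and \eqref{eq:ellbounds} follows from \eqref{eq:F}. This proves Claim I.

\medskip
\noindent\textbf{3. Stretching of the bubbles}. We next sum over the lifetimes of the bubbles.

\medskip
\noindent\textbf{Claim II}. Let $t_n=n^{-\beta/4}$. We have $\lambda_n\le C_0n^\beta/\beta$ for all $n$, and
\begin{equation}\label{eq:stretch}
S_n(t)\ge5\log n\qquad\text{for } n_1\le n\le J\text{ and }t_{n+1}\le t\le T .
\end{equation}

The upper bound follows from \eqref{eq:ellbounds} and $\sum_{k<n}k^{-\alpha}\le n^\beta/\beta$. It shows that $S_k\le s$ up to the time $T_k:=s\beta/(C_0k^\beta)$. If $n\ge n_1$ and $\sqrt n\le k<n$, then $k\ge n_0$ and $T_k\le Cn^{-\beta/2}\le t_{n+1}$. The lower bound in \eqref{eq:ellbounds} therefore gives
\[
S_n(t)\ge\sum_{\sqrt n\le k<n}c_0a_kT_k=15\sum_{\sqrt n\le k<n}\frac1k\ge5\log n .
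\]
This proves Claim II. We also record that
\begin{equation}\label{eq:crude}
e^{-Cn}\le H_n\le R_n\le\rho_{n_0}.
\end{equation}

\medskip
\noindent\textbf{4. Thickness of the layers}. Let $m_n=\int_{z>0}\xi_n\ud x$. This quantity is conserved, and $m_n\ge a_n\rho_n^2/2$. Put $\kappa=1/(8\pi M^2)$.

\medskip
\noindent\textbf{Claim III}. If $n_1\le n\le J$ and $\nrm{\zeta}_{L^\infty}\le e^{-n^2/2}$ on $[0,t]$, then
\begin{equation}\label{eq:layer}
\int_{\{\kappa H_n(t)\le z\le2MH_n(t)\}}\xi_n(t)\ud x\ge\frac{m_n}4 .
\end{equation}

Consider $P_n=\int_{z>0}z\,\xi_n\ud x$, so that $P_n'=\int_{z>0}u_z\,\xi_n\ud x$. The contribution of $U[\xi_n]$ is nonpositive by Lemma \ref{lem:basic}(b). We use \eqref{eq:key} for the other bubbles and Lemma \ref{lem:basic}(a) for $\zeta$, and obtain
\[
P_n'\le(-2\lambda_n+C\eta)P_n+Ce^{-n^2/2}m_n .
\]
Since $H_n'=-2\lambda_nH_n$, the ratio $Y=P_n/(m_nH_n)$ satisfies $Y'\le C\eta Y+Ce^{-n^2/2+Cn}$ and $Y(0)\le M/2$. Hence $Y\le M$. By Chebyshev's inequality, the region $z>2MH_n$ carries at most half of $m_n$. On the other hand, $R_n^2H_n=\rho_n^3$, so
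\[
\int_{\{0<z<\kappa H_n\}}\xi_n\ud x\le a_n\rho_n^{-1}\cdot\pi M^2R_n^2\cdot\kappa H_n=\frac{a_n\rho_n^2}8\le\frac{m_n}4 .
\]
This proves Claim III.

\medskip
\noindent\textbf{5. Construction of the stress}. Fix smooth functions $\chi$ and $g$ on $\R$ as follows:
\begin{itemize}
\item $0\le\chi\le1$, $\chi=1$ on $[1/M,2M]$, and $\supp\chi\subset[1/(2M),3M]$;
\item $g$ is odd, and on $(0,\infty)$ it takes values in $[0,1]$, equals $1$ on $[\kappa/2,2M]$ and vanishes outside $[\kappa/4,3M]$.
\end{itemize}
Let $C_*=8\pi\nrm{\chi}_{L^1}\nrm{g}_{L^1}$ and
\[
c(t)=\exp(-t^{-8/\beta}),\qquad\text{so that}\quad c(t_n)=e^{-n^2}.
\]
We define $\Sigma$ and $u$ forward in time. Set $\Sigma=0$ on $[0,t_{J+1}]$. Let $n_1\le n\le J$, and suppose that $u$ has been constructed on $[0,t_{n+1}]$, with \eqref{eq:H}. Put $\bar R=R_n(t_{n+1})$ and $\bar H=H_n(t_{n+1})$. On $I_n=(t_{n+1},t_n]$ define
\begin{equation}\label{eq:Sigma}
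(\Sigma_{ab})=\frac{b(t)}{r}\,\chi\Big(\frac r{\bar R}\Big)\begin{pmatrix}2|g|&g\\ g&2|g|\end{pmatrix}\Big(\frac z{\bar H}\Big),\qquad b(t)=\frac{c(t)}{C_*\bar R\bar H}.
\end{equation}
After the time $t_*:=t_{n_1}$ we set $\Sigma=0$ again. The matrix \eqref{eq:Sigma} is smooth, it is positive definite wherever it is nonzero, and $\int\tr\Sigma\ud x=c(t)$.

By \eqref{eq:crude}, the stress is supported in $B_{1/2}$ and $|\Sigma|+|f|\le e^{-n^2+Cn}$ on $I_n$. Adding the earlier intervals,
\[
\int_0^{t_n}\nrm{f}_{L^\infty}\ud t\le e^{-n^2/2}\le\eta .
\]
So \eqref{eq:H} and the hypothesis of Claim III hold on $I_n$ for as long as the smooth solution exists. By Claim I its vorticity stays bounded, for fixed $J$. The Beale--Kato--Majda criterion \cite{MB}, which is unaffected by a smooth force, continues the solution through $I_n$. The same applies to the two intervals on which $\Sigma=0$. Thus $u$ is defined on $[0,1]$.

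\medskip
\noindent\textbf{Claim IV}. On $I_n$ we have $\frac{d}{dt}\big(\nrm{u}_{L^2}^2+c\big)\le-c$.

\medskip
By Claim II, $S_n$ varies on $I_n$ by at most $Cn^\beta|I_n|\le Cn^{\beta-1}$. Hence $\bar R\le R_n(t)\le2\bar R$ and $\bar H/2\le H_n(t)\le\bar H$ there. By \eqref{eq:stretch},
\begin{equation}\label{eq:area}
\bar H\le n^{-15}\bar R,\qquad \bar R\bar H\le n^{-5}\rho_n^2\le2n^{-4}m_n .
\end{equation}
In particular $\supp\Sigma(t)\subset R_n(t)\cA^*$, where $|u|\le Cn^\beta\bar R$ by \eqref{eq:u}.

Abbreviate $\chi=\chi(r/\bar R)$ and $g=g(z/\bar H)$. We use $\rd_ru_r+\rd_zu_z=-u_r/r$ and $\rd_zu_r+\rd_ru_z=-r\xi+2\rd_ru_z$, and integrate by parts in $r$:
\[
\int\Sigma:\nabla u\ud x=-b\int\chi g\,\xi\ud x-4\pi b\iint\Big(\chi|g|\frac{u_r}r+(\rd_r\chi)\,g\,u_z\Big)\ud r\ud z .
\]
Every product $g\,\xi_k$ is nonnegative. Also, $\chi g=1$ on the part of $\supp\xi_n$ which appears in \eqref{eq:layer}. Counting both half-spaces, we get
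\[
\int\chi g\,\xi\ud x\ge\frac{m_n}2-Ce^{-n^2/2}.
\]
The double integral is bounded in absolute value by $Cn^\beta\bar R\bar H\le Cn^{-3}m_n$. Since $m_n\ge e^{-Cn}$, it follows that $\int\Sigma:\nabla u\le-bm_n/4$ for $n\ge n_1$. Now \eqref{eq:energy} and \eqref{eq:area} give
\[
\frac d{dt}\nrm{u}_{L^2}^2\le-\frac{m_n}{2C_*\bar R\bar H}\,c\le-\frac{n^4}{4C_*}\,c .
\]
On the other hand, $c'=\frac8\beta\,t^{-8/\beta-1}c\le Cn^3c$ on $I_n$. This proves Claim IV.

\medskip
\noindent\textbf{6. Passage to the limit and conclusion}. Denote the above pair by $(u^J,\Sigma^J)$. The choices of $n_0$ and $n_1$ did not depend on $J$. The vorticity of $u^J$ is supported in $B_1$, and for $p<\infty$ Claims I and II give
\[
\nrm{\curl u^J(t)}_{L^p}\le C+C\sum_{n}R_n\rho_n^{-1+3/p}\le C+C\sum_ne^{Cn^\beta}\rho_n^{3/p}<\infty,
\]
because $\beta<1$. Hence $u^J$ is bounded in $L^\infty_tW^{1,p}$ for $2\le p<\infty$, and $|u^J|\le C|x|^{-2}$ for $|x|\ge2$. By \eqref{eq:sub}, $\rd_tu^J$ is bounded in $L^\infty_tH^{-1}$. The Arzel\`a--Ascoli theorem provides a subsequence converging in $C([0,1];L^2\cap L^\infty)$ to a continuous swirl-free field $u$ with $u(0)=u_0$.

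The choice $\Sigma^J\equiv0$ also satisfies \eqref{eq:H}, so the same compactness argument applies to it. In that case the limit is a weak solution which conserves energy and has vorticity in $L^\infty_tL^p$. This proves (i).

We return to the stress \eqref{eq:Sigma}. By \eqref{eq:crude} and a diagonal argument, we may assume that the parameters $\bar R,\bar H$ of each interval $I_n$ converge to positive limits. Then $\Sigma^J\to\Sigma$ uniformly, where $\Sigma$ has the form \eqref{eq:Sigma} on every $I_n$ with $n\ge n_1$ and vanishes for $t>t_*$. The pair $(u,\Sigma)$ solves \eqref{eq:sub}. Consider
\[
E(t)=\nrm{u(t)}_{L^2}^2+\int\tr\Sigma(t)\ud x .
\]
Since $c(0^+)=0$, we have $E(0^+)=\nrm{u_0}_{L^2}^2$. Claim IV passes to the limit in integrated form, so $E$ is strictly decreasing on $(0,t_*]$. It jumps down at $t_*$ and is constant afterwards. Proposition \ref{prop:ci} applies, with $\mathcal O$ the set where $\Sigma\ne0$ and $t$ is none of the $t_n$. It gives solutions with $\nrm{v(t)}_{L^2}^2=E(t)$ a.e., which proves (iii).

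For (ii) we store the missing energy in a stress which exerts no force. Take $\sigma\in C_c^\infty(\R)$ with $\sigma\ge0$ and $\sigma(0)>0$, and let
\[
\Sigma_0(x)=\int_{-1}^1\sigma(|x-he_3|^2)\,(x-he_3)\otimes(x-he_3)\ud h .
\]
This field is smooth, compactly supported and meridional. For each $h$ the divergence of the integrand is a radial field centered at $he_3$, so $\dv\Sigma_0$ is a gradient. If $r>0$ and $\Sigma_0(x)\ne0$, then an interval of values of $h$ contributes, and the corresponding vectors $x-he_3$ are not parallel. Hence $\Sigma_0(x)$ is positive definite as a $2\times2$ matrix. Proposition \ref{prop:ci} therefore applies to $u$ and the stress
\[
\Sigma+\frac{\nrm{u_0}_{L^2}^2-E(t)}{\int\tr\Sigma_0\ud x}\,\Sigma_0 .
\]
The resulting solutions satisfy $\nrm{v(t)}_{L^2}=\nrm{u_0}_{L^2}$ for a.e.\ $t$.
\end{proof}

\section{Nonexistence}\label{sec:nonexist}

We deduce Theorem \ref{thm:nonexist} from Theorem \ref{thm:main}(iii) by Yudovich's energy argument \cite{Y}.

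\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
Suppose that such a solution $u$ exists, with $\delta\le1$. The Riesz transforms are bounded on $L^2$ and $BMO$. Interpolation then gives $\nrm{\nabla u(t)}_{L^p}\le Cp$ for $2\le p<\infty$, where $C$ may now depend on $u$. In particular $u$ is bounded and $\rd_tu\in L^\infty_tL^2$. Hence $u$ conserves energy.

Let $v$ be a solution from Theorem \ref{thm:main}(iii). Both $v$ and $v\otimes v$ belong to $L^\infty_tL^2$, so by density $u$ may be used as a test function in the equation for $v$. Together with the energy inequality for $v$, this gives
\[
\nrm{v(t)-u(t)}_{L^2}^2\le y(t):=2\int_0^t\!\!\int|\nabla u|\,|v-u|^2\ud x\ud\tau\qquad\text{for a.e.\ }t .
\]
Since $v-u$ is bounded, H\"older's inequality yields $y'\le Cp\,y^{1-1/p}$ with $C$ independent of $p\ge2$. Thus $y(t)\le(Ct)^p$. Letting $p\to\infty$, we find $v(t)=u(t)$ for a.e.\ $t<\min\{\delta,1/C\}$. This is impossible, because $\nrm{v(t)}_{L^2}<\nrm{u_0}_{L^2}=\nrm{u(t)}_{L^2}$ for a.e.\ $t>0$.
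\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AHK} H. Abidi, T. Hmidi, S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. 347 (2010).

\bibitem{BC} J. Bang, A. Cheskidov, \emph{Sharp ill-posedness of the Euler equations in Lorentz spaces}, arXiv:2605.16502.

\bibitem{BL1} J. Bourgain, D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).

\bibitem{BL2} J. Bourgain, D. Li, \emph{Strong ill-posedness of the 3D incompressible Euler equation in borderline spaces}, Int. Math. Res. Not. (2021).

\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).

\bibitem{BW} P. Brkic, E. Wiedemann, \emph{Wild solutions of the 3D axisymmetric Euler equations}, preprint (2024).

\bibitem{Chi} E. Chiodaroli, \emph{A counterexample to well-posedness of entropy solutions to the compressible Euler system}, J. Hyperbolic Differ. Equ. 11 (2014).

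\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml, \emph{Global ill-posedness of the isentropic system of gas dynamics}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{CJ} K. Choi, I.-J. Jeong, \emph{On vortex stretching for anti-parallel axisymmetric flows}, Amer. J. Math. 147 (2025).

\bibitem{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{Dan} R. Danchin, \emph{Axisymmetric incompressible flows with bounded vorticity}, Russian Math. Surveys 62 (2007).

\bibitem{DJ} R. Danchin, I.-J. Jeong, \emph{Global well-posedness for the incompressible Euler equations in an endpoint Sobolev space}, arXiv:2607.17110.

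\bibitem{DRS} S. Daneri, E. Runa, L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the Euler equations up to Onsager's critical exponent}, Ann. PDE 7 (2021).

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{EJ} T. M. Elgindi, I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE 3 (2017).

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{JK} I.-J. Jeong, J. Kim, \emph{Strong ill-posedness for SQG in critical Sobolev spaces}, Anal. PDE 17 (2024).

\bibitem{KJ} J. Kim, I.-J. Jeong, \emph{A simple ill-posedness proof for incompressible Euler equations in critical Sobolev spaces}, J. Funct. Anal. 283 (2022).

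\bibitem{KS} A. Kiselev, V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).

\bibitem{MB} A. J. Majda, A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{Men} F. Mengual, \emph{Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data}, Comm. Math. Phys. 405 (2024).

\bibitem{PP} H. C. Pak, Y. J. Park, \emph{Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\R^n)$}, Comm. Partial Differential Equations 29 (2004).

\bibitem{SY} T. Shirota, T. Yanagisawa, \emph{Note on global existence for axially symmetric solutions of the Euler system}, Proc. Japan Acad. Ser. A 70 (1994).

\bibitem{Sz} L. Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris 349 (2011).

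\bibitem{UY} M. R. Ukhovskii, V. I. Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech. 32 (1968).

\bibitem{Y} V. I. Yudovich, \emph{Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. 2 (1995).

\end{thebibliography}

\end{document}
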